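\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\dist}{\operatorname{dist}}

\title[Images of $\C^n$, Oka property of flag domains]
{Holomorphic images of $\C^n$\\ and\\ the Oka property of flag domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A flag domain of a simple real Lie group is either cycle connected or
the product of a compact flag manifold and a bounded symmetric domain.
It is shown that in the first case it is an Oka manifold. This is
deduced from two theorems on arbitrary connected complex manifolds.
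The first states that a manifold is Oka if and only if it is dominable
by $\C^n$ at every point, and if and only if it is a holomorphic image
of $\C^n$. The second states that a manifold is dominable at every
point of a very free rational curve. It also follows that all
rationally connected projective manifolds are Oka, and that every
finitely presented group is the fundamental group of a compact Oka
threefold.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex semisimple Lie group, $Z=G/Q$ one of
its flag manifolds and $G_0$ a connected real form with simple Lie
algebra. An open $G_0$-orbit $D\subset Z$ is a \emph{flag domain}. We
assume that $D\neq Z$. A maximal compact subgroup of $G_0$ has a
unique complex orbit $C_0$ in $D$, the \emph{base cycle}, which is
itself a flag manifold (\cite{W}, see also \cite{FHW}). The domain is
\emph{cycle connected} if any two of its points lie on a connected
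finite union of translates $gC_0\subset D$, $g\in G$.

There are two kinds of flag domains (\cite{W}, \cite[\S3]{H}). If $D$
is not cycle connected, then it is biholomorphic to
$C_0\times\widehat D$, where $\widehat D$ is a bounded symmetric
domain of positive dimension. If it is cycle connected, then
$\mathcal O(D)=\C$. The second class contains the non-classical period
domains of Hodge theory, and most of what is known about it expresses
rigidity. Huckleberry \cite{H} proved that the component of the base
cycle in the cycle space is Kobayashi-hyperbolic, and deduced that
$\mathrm{Aut}(D)$ is a Lie group. These domains are also pseudoconcave
(\cite{HHL}). The purpose of this paper is to show that, as targets of
holomorphic maps, they are nevertheless as flexible as $Z$ itself.

In what follows $X$ is a connected complex manifold of dimension
$n\geq1$, and a holomorphic map $\C^k\to X$ is called \emph{entire}.
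One says that $X$ is an \emph{Oka manifold} if every holomorphic map
to $X$ from a neighborhood of a compact convex set $K\subset\C^m$,
$m\geq 1$, is a uniform limit on $K$ of entire maps. By Forstneri\v c's
theorem, which extends work of Grauert and Gromov \cite{Gr}, this is
equivalent to the Oka principle, with approximation and interpolation,
for maps from all Stein manifolds to $X$ (\cite{F1},
\cite[Chapter 5]{F2}).

\begin{theorem}\label{flag}
For a flag domain $D$ of dimension $n$ the following are equivalent.
\begin{enumerate}
\item $D$ is cycle connected.
\item $D$ is an Oka manifold.
\item There is a surjective holomorphic map $\C^n\to D$.
\end{enumerate}
\end{theorem}

Some domains in projective space, such as the complement of a closed
ball, are covered by Kusakabe's work on complements of polynomially
convex sets (\cite{Ku2}, see also \cite{FW}). That method depends on
the large automorphism group of $\C^n$. The proof given here uses
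group theory only at the very end. It rests on two results about
arbitrary complex manifolds, which are the main results of the paper.

The manifold $X$ is \emph{dominable at $x$} if there is an entire map
$\Phi:\C^n\to X$ with $\Phi(0)=x$ and $d\Phi_0$ invertible. These
points form an open set $X_\dom$, and $X$ is \emph{strongly dominable}
if $X_\dom=X$. Oka manifolds are strongly dominable. The converse is
one of the basic questions of the subject (see \cite{FL} and
\cite[Chapter 7]{F2}).

\begin{theorem}\label{oka}
For a connected complex manifold $X$ of dimension $n$ the following
are equivalent.
\begin{enumerate}
\item $X$ is an Oka manifold.
\item There is a surjective holomorphic map $\C^k\to X$ for some $k$.
\item The $(2n-1)$-dimensional Hausdorff measure of
$X\setminus X_\dom$ is zero.
\item $X$ is strongly dominable.
\end{enumerate}
If these conditions hold, one can take $k=n$ in {\rm(2)}.
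\end{theorem}

That (1) implies (2), with $k=n$, is a theorem of Forstneri\v c
\cite{F3}. The new part is the way back. The closest earlier results
known to us are the following two. Kusakabe \cite{Ku1} proved that a
manifold covered by Zariski open Oka subsets is Oka. Alarc\'on and
Forstneri\v c \cite{AF} proved that (3) implies the Oka property for
maps from open \emph{Riemann surfaces}.

A holomorphic map $c:\PP_1\to X$ is a \emph{very free rational curve}
if $c^*TX$ is a sum of line bundles of positive degree. No
compactness, algebraicity or K\"ahler assumption is made in the next
statement.

\begin{theorem}\label{rational}
A complex manifold is dominable at every point of a very free rational
curve.
\end{theorem}

Together the two theorems have the following consequences.

\begin{corollary}\label{examples}
The following are Oka manifolds:
\begin{enumerate}
\item every rationally connected projective manifold, in particular
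every Fano manifold;
\item the twistor space of every connected anti-self-dual
four-manifold;
\item every Kummer surface.
\end{enumerate}
Every finitely presented group is the fundamental group of a compact
Oka manifold of dimension three.
\end{corollary}

For rationally connected projective manifolds, Campana and Winkelmann
\cite{CW} constructed dense entire curves. Runge approximation for
maps from Riemann surfaces by attaching many rational curves goes back
to Gournay \cite{Go}.

Let us indicate the method. A map on a polydisc is extended,
approximately, in one variable at a time. Such an extension requires a
hypothesis on the map, and the difficulty is to recover this
hypothesis for the next variable. In both proofs this is achieved by
the substitution
\begin{equation}\label{shear}
z_1\longmapsto z_1+T(z_2/r)^l,\qquad l\gg0 .
\end{equation}
It is almost the identity for $|z_2|<r$, but it carries the face
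$|z_2|=r$ far out in the $z_1$-direction, where the map has just been
constructed and has a known form. Shears of this kind are familiar
from the construction of Fatou--Bieberbach maps (\cite{DE,RR}). The
division of an annulus into sectors in \S\ref{polydiscs} is adapted
from \cite{AF}, and \S\ref{gluing} is a variant of Forstneri\v c's
gluing of sprays (\cite[Chapter 5]{F2}).

Theorem \ref{rational} is proved in \S\ref{curves}, and Theorem
\ref{oka}, independently, in \S\S\ref{gluing}--\ref{convex}. Flag
domains and the other examples are treated in \S\ref{applications}.

We fix a complete distance on $X$. A map is holomorphic on a compact
set if it is holomorphic on some neighborhood of it. We write
$\Delta_r=\{w\in\C;\ |w|\le r\}$. A \emph{polydisc} is a product
$P=\Delta_{r_1}\times\dots\times\Delta_{r_m}$ with all $r_i>0$, often
written as $\Delta_{r_1}\times P'$ with coordinates $z=(z_1,z')$.

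\section{Dominability along rational curves}\label{curves}

This section contains the proof of Theorem \ref{rational}. Fix
$q\in X$ and identify a neighborhood of $q$ with a ball in $\C^n$, so
that $q=0$. A holomorphic map $g:P\to X$ on a polydisc $P\subset\C^m$
is \emph{joined to $q$} if there is a holomorphic map $F$ from a
neighborhood of $\PP_1\times P\times\{0\}$ in
$\PP_1\times\C^m\times\C^n$ to $X$ with
$$
F(0,z,0)=g(z),\qquad F(\infty,z,v)=v .
$$

\begin{lemma}\label{rational step}
Let $g:\Delta_r\times P'\to X$ be joined to $q$ and let $R>r$. Then
$g$ is a uniform limit of holomorphic maps $\Delta_R\times P'\to X$
which are joined to $q$.
\end{lemma}

\begin{proof}
Choose $r<a<b<d$, a bounded open neighborhood $U'$ of $P'$ and a small
$\delta>0$ such that $F$ is holomorphic on
$\PP_1\times\Delta_d\times\overline{U'}\times\{|v|\le3\delta\}$. Put
$\Omega=\{b<|z_1|<d\}\times U'$. On $\Omega$ the functions $(z_1/a)^l$
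tend uniformly to $\infty$. For large $l$ we may therefore write, in
the chart at $q$,
$$
F\big((z_1/a)^l,z,v\big)=v+e_l(z,v),\qquad z\in\Omega,\ |v|<3\delta,
$$
where $e_l\to0$ uniformly.

Consider the Banach space of bounded holomorphic maps
$h:\Omega\times\{|v|<\delta\}\to\C^n$. The Laurent expansion in $z_1$
gives $h=h_++h_-$, where $h_+$ extends to $|z_1|<d$, and $h_-$ extends
to $|z_1|>b$ and vanishes at $z_1=\infty$. Both operators
$h\mapsto h_\pm$ are bounded for the sup norms. By the Cauchy
estimates for $e_l$, for large $l$ the map
$h\mapsto-e_l(z,v+h_+)$ is a contraction of a fixed small ball about
$0$. Its fixed point satisfies $\|h\|\le\|e_l\|$ and
$$
v+h_++e_l(z,v+h_+)=v-h_- .
$$
Hence the two formulas
$$
H(z,v)=
\begin{cases}
F\big((z_1/a)^l,z,v+h_+(z,v)\big), & |z_1|<d,\\
v-h_-(z,v), & |z_1|>b,
\end{cases}
$$
define a holomorphic map $H:\PP_1\times U'\times\{|v|<\delta\}\to X$
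with $H(\infty,z',v)=v$. As $l\to\infty$, the maps $g^+=H(\cdot,0)$
converge to $g$ uniformly on $\Delta_r\times P'$.

Addition is a holomorphic map $\PP_1\times\C\to\PP_1$. Thus
$$
F^+(t,z,v):=H(z_1+t,z',v)
$$
is holomorphic near $\PP_1\times\Delta_R\times P'\times\{0\}$, and it
joins $g^+$ to $q$.
\end{proof}

\begin{proposition}\label{joined}
A map $g:P\to X$ which is joined to $q$ is a uniform limit on $P$ of
entire maps.
\end{proposition}

\begin{proof}
The condition of being joined to $q$ does not distinguish any
variable. Starting with $g_1=g$ on $P_1=P$, apply the Lemma to the
variables in cyclic order, each time doubling the corresponding
radius. This gives maps $g_\nu:P_\nu\to X$ with
$\dist(g_{\nu+1},g_\nu)<2^{-\nu}\varepsilon$ on $P_\nu$. The $P_\nu$
exhaust $\C^m$. So $g_\nu$ converges locally uniformly to an entire
map, which is within $\varepsilon$ of $g$ on $P$.
\end{proof}

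\noindent{\it Proof of Theorem \ref{rational}.}
Let $c$ be very free, with the given point at $p=c(0)$, and put
$q=c(\infty)$. The graph of $c$ in $\PP_1\times X$ has normal bundle
$c^*TX$, and $H^1(\PP_1,c^*TX)=0$. By Kodaira's theorem \cite{Kod},
$c$ belongs to a holomorphic family of maps $\PP_1\to X$ whose
parameter space is smooth with tangent space $H^0(\PP_1,c^*TX)$. Since
also $H^1(\PP_1,c^*TX(-2))=0$, evaluation at $0$ and $\infty$ is, near
$c$, a submersion from this space to $X\times X$.

A local section of this submersion is a family $F(t,z,v)$ with
$F(0,z,v)=g(z)$ and $F(\infty,z,v)=v$, where $g$ is a coordinate
parametrization of a neighborhood of $p=g(0)$. Thus $g$ is joined to
$q$ on a small polydisc in $\C^n$, and Proposition \ref{joined}
applies. An entire map sufficiently close to $g$ takes the value $p$
at a point where its differential is invertible. \qed

\section{Factorization and gluing}\label{gluing}

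Here we introduce the two notions used in the proof of Theorem
\ref{oka} and prove the gluing statement that we need.

\subsection*{Tubes and factorizations}
Let $K\subset\C^m$ be compact and convex and let $f:K\to X$ be
holomorphic. A \emph{tube} about $f$ is a holomorphic map $\sigma$
from a neighborhood of $K\times\{0\}$ in $\C^m\times\C^n$ to $X$ such
that $\sigma(z,0)=f(z)$ and $\partial_v\sigma(z,0)$ is invertible.
Then $(z,v)\mapsto(z,\sigma(z,v))$ is biholomorphic from a
neighborhood of $K\times\{0\}$ onto a neighborhood of the graph of $f$
over $K$.

Tubes always exist. Over a convex open neighborhood of $K$ the bundle
$f^*TX$ is trivial, and the graph of $f$ has a Stein neighborhood by
Siu's theorem \cite{S}. One extends a frame of $f^*TX$ to vector
fields on this neighborhood which are tangent to the factor $X$, and
composes their local flows.

We say that $f$ \emph{factors through $\C^k$ on $K$} if
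$f=\Phi\circ\varphi$ near $K$, where $\varphi$ is holomorphic and
$\Phi:\C^k\to X$ is entire and submersive at every point of
$\varphi(K)$. The number $k$ may be increased by adding dummy
variables. If its value is irrelevant, we just say that $f$
\emph{factors} on $K$. In that case $f(K)\subset X_\dom$. Moreover $f$
is then a uniform limit on $K$ of entire maps, because $\varphi$ can
be approximated by polynomials.

\begin{lemma}\label{tube approximation}
If for some $\delta>0$ a tube $\sigma$ about $f$ is a uniform limit of
entire maps on $K\times\Delta_\delta^n$, then $f$ factors on $K$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. An entire map $\Psi$ close to
$\sigma$ can be written near $K\times\Delta^n_\delta$ as
$\Psi(z,v)=\sigma(z,v+e(z,v))$, with $e$ holomorphic and small. For
$z$ near $K$ the map $v\mapsto-e(z,v)$ is a contraction of
$\Delta^n_{\delta/2}$. Its fixed point $v(z)$ is holomorphic in $z$.
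We have $\Psi(z,v(z))=f(z)$, and $\partial_v\Psi$ is invertible at
$(z,v(z))$.
\end{proof}

\subsection*{Sprays and lifts}
By a \emph{spray with $N$ parameters} over a compact set
$K\subset\C^M$ we mean a holomorphic map $s(z,u)$ from a neighborhood
of $K\times\{0\}$ in $\C^M\times\C^N$ to $X$. Its \emph{core} is
$s(\cdot,0)$. The spray \emph{lifts to $\C^k$ over} a compact set
$S\subset K$ if, near $S\times\{0\}$,
$$
s=\Phi\circ\varphi,\qquad \operatorname{rank}\partial_u\varphi=k,
$$
with $\varphi$ holomorphic and $\Phi:\C^k\to X$ entire. It then also
lifts over a compact neighborhood of $S$.

It is important that the rank condition is now imposed on $\varphi$,
and not on $\Phi$ or $s$. The maps constructed below cannot be kept
away from the critical set of $\Phi$, which may be a hypersurface. The
condition on $\varphi$, on the other hand, can be restored by general
position when $N$ is large.

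\begin{lemma}\label{lifting}
{\rm(a)} Let $\sigma$ be a tube about $f:K\to X$, and suppose that $f$
factors through $\C^k$ on a compact convex set $S\subset K$. For
$N\geq k$ the spray $s(z,u)=\sigma(z,u_1,\dots,u_n)$ with $N$
parameters lifts to $\C^k$ over $S$.

{\rm(b)} Let $S'\subset\C^{m-1}$ be compact and convex and let $f$ be
holomorphic near $\{\zeta\}\times S'$ in $\C^m$. If $f(\zeta,\cdot)$
factors on $S'$, then $f$ factors on $\{\zeta\}\times S'$.
\end{lemma}

\begin{proof}
(a) Let $f=\Phi\circ\varphi_0$ be the factorization. For $z$ near $S$
and small $w\in\C^k$ write $\Phi(\varphi_0(z)+w)=\sigma(z,a(z,w))$.
Then $a(z,0)=0$ and $\partial_wa(z,0)$ has rank $n$. Over a convex
neighborhood of $S$ its kernel is a trivial bundle and a direct
summand. So there is a holomorphic $(k-n)\times k$ matrix $b(z)$ such
that $w\mapsto(a(z,w),b(z)w)$ has invertible differential at $0$. If
$\omega(z,\cdot)$ is the local inverse, then
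$\varphi(z,u)=\varphi_0(z)+\omega(z,u_1,\dots,u_k)$ is the required
lift.

(b) Let $\tau$ be a tube about $f(\zeta,\cdot)=\Phi\circ\varphi_0$.
The proof of (a) gives $\tau(z',v)=\Phi(\varphi_1(z',v))$ with
$\varphi_1(z',0)=\varphi_0(z')$. Near $\{\zeta\}\times S'$ we have
$f(z)=\tau(z',v(z))$, with $v$ holomorphic and $v(\zeta,z')=0$. Hence
$f(z)=\Phi(\varphi_1(z',v(z)))$ is a factorization.
\end{proof}

\begin{proposition}\label{glue}
Let $A,B\subset\C^M$ be compact sets such that $A\cup B$ is convex and
$\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let
$B$ be the disjoint union of compact sets $B_1,\dots,B_J$, and let
$E_j\supset A\cap B_j$ be compact and polynomially convex. Suppose
that $s$ is a spray over $A\cup E_1\cup\dots\cup E_J$ with
$N\geq k+M$ parameters which lifts to $\C^k$ over each $E_j$.

Then there is a spray $\tilde s$ over $A\cup B$ with $N$ parameters
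which lifts to $\C^k$ over each $B_j$ and over each $A\cap E_j$, and
whose core is as close as desired to that of $s$ on $A$.
\end{proposition}

\begin{proof}
\emph{Approximation of the lifts.} Choose a ball $W\subset\C^N$ about
$0$, an open set $U_A\supset A$ and open polynomial polyhedra
$U_j\supset E_j$ with the following properties: $s$ is defined on
$U_A\times5W$, and on $U_j\times5W$ we have $s=\Phi_j\circ\varphi_j$
with $\partial_u\varphi_j$ of rank $k$. Since $U_j\times5W$ is Stein,
$\partial_u\varphi_j$ has a holomorphic right inverse $R_j(z,u)$. Fix
open sets $U_j'$ with $E_j\subset U_j'\Subset U_j$.

By the Oka--Weil theorem, $\varphi_j$ is a locally uniform limit of
polynomial maps $\psi_j:\C^M\times\C^N\to\C^k$. The $k\times N$
matrices of rank less than $k$ form a variety of codimension $N-k+1$.
After adding to $\psi_j$ a small generic linear function of $u$, we
may therefore assume that
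\begin{equation}\label{critical}
\Sigma_j:=\{\operatorname{rank}\partial_u\psi_j<k\}
\quad\text{has dimension at most}\quad M+k-1<N .
\end{equation}

The differential of $w\mapsto\varphi_j(z,u+R_j(z,u)w)$ at $0$ is the
identity. So if $\psi_j$ is close to $\varphi_j$, the equation
$\psi_j(z,u+R_j(z,u)w)=\varphi_j(z,u)$ has a unique small solution
$w$, which is holomorphic on $U_j'\times4W$. With $c_j=R_jw$ this
reads
\begin{equation}\label{transition}
\varphi_j(z,u)=\psi_j\big(z,u+c_j(z,u)\big)
\quad\text{on }U_j'\times4W .
\end{equation}
Here $c_j\to0$ uniformly as $\psi_j\to\varphi_j$.

\emph{Linear splitting.} This step does not depend on the $\psi_j$.
Let $\chi$ be a smooth function on $\C^M$ which is $0$ near
$\overline{A\setminus B}$ and $1$ near $\overline{B\setminus A}$.
Denote open $t$-neighborhoods by $A(t)$, $B(t)$ and so on. Fix $t$ so
small that $A(t)\subset U_A$, the $B_j(t)$ are disjoint,
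$A(t)\cap B_j(t)\subset U_j'$, and $\chi$ is $0$ on
$(A\setminus B)(t)$ and $1$ on $(B\setminus A)(t)$. Choose a smoothly
bounded strongly convex domain $\Omega$ with
$A\cup B\subset\Omega\subset A(t)\cup B(t)$. Put
$\Omega_A=\Omega\cap A(t)$ and $\Omega_B=\Omega\cap B(t)$.

If $h$ is bounded and holomorphic on $\Omega_A\cap\Omega_B$, then
$\chi h$, $(\chi-1)h$ and $h\bar\partial\chi$ extend smoothly by zero
to $\Omega_A$, $\Omega_B$ and $\Omega$ respectively. On $\Omega$ the
$\bar\partial$-equation for closed $(0,1)$-forms has a linear solution
operator $\mathcal T$ which is bounded for the sup norms (see
\cite{HL}). Thus
$$
\mathcal Ah=\chi h-\mathcal T(h\bar\partial\chi),\qquad
\mathcal Bh=(\chi-1)h-\mathcal T(h\bar\partial\chi)
$$
define bounded operators into the bounded holomorphic functions on
$\Omega_A$ and $\Omega_B$, with $\mathcal Ah-\mathcal Bh=h$. Being
bounded and linear, they preserve holomorphic dependence on $u$.

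\emph{Nonlinear splitting.} Let $c$ be the map on
$(\Omega_A\cap\Omega_B)\times4W$ which equals $c_j$ over $B_j(t)$. If
$c$ is small, then $h\mapsto-c(z,u+\mathcal Ah)$ is a contraction of a
fixed small ball in the space of bounded holomorphic maps
$(\Omega_A\cap\Omega_B)\times W\to\C^N$. Its fixed point satisfies
$\|h\|\le\|c\|$. The maps $\alpha=u+\mathcal Ah$ and
$\beta=u+\mathcal Bh$ are uniformly close to $u$, so
$\partial_u\alpha$ and $\partial_u\beta$ are invertible for
$u\in\frac12W$. They satisfy $\alpha+c(z,\alpha)=\beta$. By
\eqref{transition}, the formulas
$$
\hat s(z,u)=
\begin{cases}
s(z,\alpha(z,u)), & z\in\Omega_A,\\
\Phi_j\big(\psi_j(z,\beta(z,u))\big), & z\in\Omega\cap B_j(t),
\end{cases}
$$
define a holomorphic map $\hat s:\Omega\times W\to X$.

\emph{The rank condition.} The map $(z,u)\mapsto(z,\beta(z,u))$ is
locally biholomorphic on $\Omega_B\times\frac12W$. By \eqref{critical},
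the preimages of the $\Sigma_j$ project to a set of measure zero in
$\frac12W$. Choose a small $u_0$ outside this set and put
$\tilde s(z,u)=\hat s(z,u+u_0)$. Then $\psi_j(z,\beta(z,u+u_0))$ is a
lift over $B_j$, and $\varphi_j(z,\alpha(z,u+u_0))$ is a lift over
$A\cap E_j$. On $A$ the core is $s(z,\alpha(z,u_0))$, which is as
close to $s(z,0)$ as we wish.
\end{proof}

\section{Approximation on polydiscs}\label{polydiscs}

Fix integers $M\geq2$, $k$ and $N\geq k+M$. Until the end of the proof
of the next proposition, sprays have $N$ parameters and lifts are
lifts to $\C^k$. A spray over
$P=\Delta_{r_1}\times\dots\times\Delta_{r_M}$ is called
\emph{$i$-admissible} if it lifts over each of the slices
$$
P\cap\{z_i=\zeta\},\qquad|\zeta|=r_i .
$$
No relation is required between the entire maps used for different
slices. The following is the central step of the paper.

\begin{proposition}\label{admissible}
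Let $s$ be a $1$-admissible spray over $P$ and let $0<\theta<1$. Then
the core of $s$ is a uniform limit on $\theta P$ of entire maps
$\C^M\to X$.
\end{proposition}

\subsection*{Extension in one variable}
We first extend in $z_1$, in such a way that near the new boundary the
spray lifts over discs of a large radius prescribed in advance.

\begin{lemma}\label{one variable}
Let $s$ be a $1$-admissible spray over $P=\Delta_r\times P'$, and let
$R\geq r$ and $\varepsilon>0$. There are $T>0$ and a spray $\tilde s$
over $\Delta_{T+R}\times P'$ such that
\begin{enumerate}
\item the cores of $s$ and $\tilde s$ are $\varepsilon$-close on $P$;
\item $\tilde s$ lifts over $(\lambda+\Delta_R)\times P'$ whenever
$|\lambda|=T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r=1$. Let $\zeta_j=e^{2\pi ij/J}$, with indices
modulo $J\geq4$, and let $I_j$ be the closed arc from $\zeta_j$ to
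$\zeta_{j+1}$. By compactness of the circle, for large $J$ each $I_j$
has a compact neighborhood $V_j\subset\C$ such that $s$ is defined and
lifts over $V_j\times P'$.

Choose $T>3R+2$ so large that the disc $T\zeta_j+\Delta_{3R}$ lies in
the sector $|\arg(w/\zeta_j)|<\pi/J$. Define
\begin{gather*}
L_j=[\zeta_j,T\zeta_j]\cup(T\zeta_j+\Delta_{3R}),\\
Y=\Delta_1\cup L_1\cup\dots\cup L_J,\qquad
Y_j=L_j\cup I_j\cup L_{j+1}.
\end{gather*}
Thus $Y$ is the unit disc with $J$ large discs attached by radial
segments. The sets $Y$ and $Y_j$ have connected complements.

The function on $Y$ which is the identity on $\Delta_1$ and the
constant $\zeta_j$ on $L_j$ is continuous, and holomorphic in the
interior. By Mergelyan's theorem it can be approximated uniformly by a
polynomial $\rho$. If the approximation is good enough, then
$$
s_1(z,u)=s(\rho(z_1),z',u)
$$
is a spray over $Y\times P'$ whose core is $\varepsilon/2$-close to
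that of $s$ on $P$, and $\rho$ maps $Y_j$ into the interior of $V_j$.
Choose a polynomially convex compact neighborhood $E_j^0$ of $Y_j$
with $\rho(E^0_j)\subset V_j$. Then $s_1$ is defined and lifts over
$E_j^0\times P'$.

Let $Y^*=\Delta_1\cup\bigcup_j[\zeta_j,(T+R)\zeta_j]$, a subset of
$Y$. For $0<\eta<1/3$ put
\begin{align*}
A^0&=\{w\in\Delta_{T+R};\ \dist(w,Y)\le2\eta\},\\
B^0&=\{w\in\Delta_{T+R};\ \dist(w,Y^*)\geq\eta\}.
\end{align*}
These sets cover $\Delta_{T+R}$. The distance to $Y^*$ is less than
$\eta$ on $A^0\setminus B^0$ and greater than $2\eta$ on
$B^0\setminus A^0$, so the two differences have disjoint closures. The
set $B^0$ is the disjoint union of its intersections $B_j^0$ with the
closed sectors $\{|w|\geq1,\ w/|w|\in I_j\}$. The intersection of $Y$
with such a sector lies in $Y_j$. Hence, for small $\eta$, we have
$A^0\cap B_j^0\subset E_j^0$, and $s_1$ is defined over
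$A^0\times P'$.

Apply Proposition \ref{glue} to $s_1$ and the products of $A^0$,
$B_j^0$, $E_j^0$ with $P'$. We obtain a spray $\tilde s$ over
$\Delta_{T+R}\times P'$ which satisfies (1) and lifts over each
$B_j^0\times P'$ and each $(A^0\cap E_j^0)\times P'$.

Now let $|\lambda|=T$. If the disc $\lambda+\Delta_R$ lies in $B^0$,
then it lies in one $B_j^0$. Otherwise $\lambda$ is within $R+\eta$ of
one of the rays $\R_{\geq0}\zeta_j$, and therefore
$|\lambda-T\zeta_j|\le\sqrt2(R+\eta)\le2R$. In this case
$$
\lambda+\Delta_R\subset L_j\cap\Delta_{T+R}\subset A^0\cap E_j^0 .
$$
In both cases (2) holds.
\end{proof}

\subsection*{Passing to the next variable}
We now use the substitution \eqref{shear}.

\medskip\noindent{\it Proof of Proposition \ref{admissible}.}
Apply the Lemma with $R=2r_1$, and for $l\geq1$ define
$$
s^+(z,u)=\tilde s\big(z_1+T(z_2/r_2)^l,z_2,\dots,z_M,u\big).
$$
This is a spray over $P^+=\Delta_{2r_1}\times P'$, because on $P^+$
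the first argument lies in $\Delta_{T+R}$. If $|\zeta|=r_2$, the
substitution maps the slice $P^+\cap\{z_2=\zeta\}$ into
$(\lambda+\Delta_R)\times P'$, where $\lambda=T(\zeta/r_2)^l$ has
modulus $T$. It does not involve $u$, so composing it with a lift of
$\tilde s$ gives a lift of $s^+$. Thus $s^+$ is $2$-admissible. On
$\theta P$ the substitution moves points by at most $T\theta^l$. Hence
for large $l$ the cores of $s^+$ and $s$ are $2\varepsilon$-close on
$\theta P$.

The numbers $k$, $M$, $N$ have not changed. We may therefore repeat
the construction with the pair $(z_2,z_3)$ in place of $(z_1,z_2)$,
and so on, with indices modulo $M$. We obtain sprays over increasing
polydiscs $P=P_1\subset P_2\subset\cdots$ whose cores satisfy
$\dist(g_{\nu+1},g_\nu)<2^{-\nu}\varepsilon$ on $\theta P_\nu$, for
any prescribed $\varepsilon$. Since $P_{\nu+M}=2P_\nu$, the sets
$\theta P_\nu$ exhaust $\C^M$. So $g_\nu$ converges to an entire map
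which is within $\varepsilon$ of $g_1$ on $\theta P$. \qed

\subsection*{A maximum principle for factorization}
The proposition will be used in the following form, in which no
assumption is made on $X$.

\begin{proposition}\label{maximum}
Let $m\geq1$ and let $f$ be a holomorphic map from the polydisc
$P=\Delta_r\times P'\subset\C^m$ to $X$. If $f(\zeta,\cdot)$ factors
on $P'$ whenever $|\zeta|=r$, then $f$ factors on $\theta P$ for all
$0<\theta<1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lifting}(b), $f$ factors on each slice
$\{\zeta\}\times P'$ with $|\zeta|=r$. Such a factorization is also
valid on nearby slices, so by compactness one value of $k$ serves for
all of them. Put $M=m+n$ and $N=k+M$. Let $\sigma$ be a tube about $f$
and let $s(z,u)=\sigma(z,u_1,\dots,u_n)$. By Lemma \ref{lifting}(a),
$s$ lifts to $\C^k$ over each of these slices.

We now regard the variable $v$ of the tube as part of the source. For
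small $\delta$,
$$
s'\big((z,v),u\big)=s\big(z,u+(v,0)\big)
$$
is a spray over the polydisc $P\times\Delta_\delta^n\subset\C^M$ with
core $\sigma$. Finitely many lifts of $s$ cover the circle, and each
is defined for $u$ in a neighborhood of $0$. Hence $s'$ is
$1$-admissible if $\delta$ is small enough. By Proposition
\ref{admissible}, $\sigma$ is a uniform limit of entire maps on
$\theta P\times\Delta^n_{\theta\delta}$. Lemma
\ref{tube approximation} completes the proof.
\end{proof}

A map from the one-point space $\C^0$ factors exactly when its value
lies in $X_\dom$. So the case $m=1$ reads as follows.

\begin{corollary}\label{discs}
If a holomorphic map $f:\Delta_r\to X$ sends the boundary circle into
$X_\dom$, then $f(\Delta_r)\subset X_\dom$.
\end{corollary}

\begin{corollary}\label{all polydiscs}
If $X$ is strongly dominable, then every holomorphic map from a
polydisc $P\subset\C^m$ to $X$ factors on $P$.
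\end{corollary}

\begin{proof}
For $m=0$ this is the hypothesis. The induction step is Proposition
\ref{maximum}, applied on a polydisc slightly larger than $P$.
\end{proof}

\section{Characterization of Oka manifolds}\label{convex}

It remains to pass from polydiscs to arbitrary convex sets. Call a
compact convex set $K\subset\C^m$ an \emph{approximation set} if, for
every polydisc $P\subset\C^l$, $l\geq0$, every holomorphic map
$K\times P\to X$ is a uniform limit of entire maps. This notion is
invariant under complex affine automorphisms of $\C^m$. If $K$ is an
approximation set, then every holomorphic map $K\times P\to X$
factors. This follows from Lemma \ref{tube approximation}, since the
definition applies to a tube on $K\times P\times\Delta^n_\delta$.

\begin{proposition}\label{polytopes}
If $X$ is strongly dominable, then every compact convex polytope
$K\subset\C^m$ is an approximation set.
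\end{proposition}

\begin{proof}
Suppose first that $K$ is a product of compact convex subsets of $\C$,
which may be segments or points. A holomorphic map $f$ on $K\times P$
is defined on a product of bounded convex plane domains. The Riemann
mapping theorem gives a biholomorphic map $\kappa$ from this product
onto an open polydisc. By Corollary \ref{all polydiscs},
$f\circ\kappa^{-1}$ factors on a closed polydisc containing
$\kappa(K\times P)$. So $f$ factors on $K\times P$, and is a uniform
limit of entire maps.

In general we use induction on the real dimension $d$ of $K$. The case
$d=0$ has just been treated. After a complex affine change of
coordinates, the real affine span of $K$ is
$V=\C^a\times\R^b\times\{0\}$. Choose a product $L_0\subset V$ of
squares, segments and points which contains $K$, and write
$$
K=L_0\cap\{\ell_1\le0\}\cap\dots\cap\{\ell_p\le0\}
$$
with real affine functions $\ell_i$ which are nonconstant on $V$. We
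know that $L_0$ is an approximation set, and we remove the
inequalities one at a time. It is thus enough to prove the following.
Let $L\subset V$ be a convex polytope and $\ell$ a real affine
function, nonconstant on $V$, with $L^-=L\cap\{\ell\le0\}$ nonempty.
Then every holomorphic map $f:L^-\times P\to X$ is a uniform limit of
holomorphic maps $L\times P\to X$.

If $S=L\cap\{\ell=0\}$ is empty, then $L^-=L$. Otherwise $S$ is a
polytope of dimension less than $d$, and by induction $f$ factors
through some $\C^k$ on $S\times P$. By Lemma \ref{lifting}(a), $f$ is
the core of a spray $s$ over $L^-\times P$, with as many parameters as
we like, which lifts to $\C^k$ over $S\times P$. Put
$$
A=(L\cap\{\ell\le\eta\})\times P,\qquad
B=(L\cap\{\ell\geq0\})\times P .
$$
For small $\eta>0$ the spray is defined over $A$ and lifts over the
convex set $A\cap B$. Proposition \ref{glue}, with $J=1$ and
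$E_1=A\cap B$, gives a spray over $A\cup B=L\times P$ whose core
approximates $f$.
\end{proof}

\noindent{\it Proof of Theorem \ref{oka}.}
(1)$\Rightarrow$(2). By \cite{F3}, every connected Oka manifold of
dimension $n$ is the image of a holomorphic map from $\C^n$.

(2)$\Rightarrow$(3). If $\Phi:\C^k\to X$ is surjective, then every
point of $X\setminus X_\dom$ is a critical value of $\Phi$. The
critical set is analytic, and is a countable union of complex
submanifolds on each of which $\Phi$ has constant rank less than $n$.
So the critical values lie in a countable union of submanifolds of
real dimension at most $2n-2$.

(3)$\Rightarrow$(4). Let $x\in X$ be the center of a coordinate ball,
and let $E$ be the part of $X\setminus X_\dom$ in the punctured ball.
The map $z\mapsto([z],|z|)$ to the $(2n-1)$-dimensional manifold
$\PP_{n-1}\times\R_{>0}$ is locally Lipschitz, so the image of $E$ has
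measure zero. Therefore some small circle centered at $x$ in a complex
line misses $E$. By Corollary \ref{discs}, $x\in X_\dom$.

(4)$\Rightarrow$(1). Every compact convex set has a basis of
neighborhoods which are convex polytopes. Apply Proposition
\ref{polytopes}. \qed

\begin{corollary}\label{permanence}
A connected complex manifold $X$ is Oka in each of the following
cases.
\begin{enumerate}
\item It is the image of a connected Oka manifold under a holomorphic
map.
\item It is a union of open subsets which are Oka.
\item The complement of a proper closed analytic subset is Oka.
\item It is homogeneous under its group of holomorphic automorphisms
and is dominable at one point.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case condition (2) of Theorem \ref{oka} holds, in the
third case condition (3), and in the other two condition (4).
\end{proof}

\noindent{\bf Remark.} Without homogeneity, dominability at one point
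is not enough. Let $\Omega\subset\C^2$ be a Fatou--Bieberbach domain
which is not dense. Let $X$ be its union with an open ball which meets
$\Omega$ and has a boundary point outside $\overline\Omega$. A local
peak function at that point gives a nonconstant bounded
plurisubharmonic function on $X$. So $X$ is not an image of $\C^2$.

\section{Flag domains and other examples}\label{applications}

\subsection*{Cycle connected domains}
We return to the notation of the Introduction. Cycle connectivity
enters only through the following statement.

\begin{proposition}\label{very free}
A cycle connected flag domain contains a very free rational curve.
\end{proposition}

\begin{proof}
By the Bruhat decomposition, $G$ has a dense open orbit $\mathcal U$
in $Z\times Z$. Choose $(p,q)\in\mathcal U\cap(D\times D)$, and join
$p$ to $q$ by a chain of translates of $C_0$ in $D$. Each translate is
a flag manifold, so any two of its points are joined within it by a
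chain of rational curves. We thus obtain a map $c_0:C\to D$, where $C$
is a chain of projective lines, whose image contains $p$ and $q$.

Since $TZ$ is globally generated, $c_0^*TZ$ is semipositive on every
component of $C$. Such a map is smoothable (\cite[II.7.6]{Kol}). This
means that $C$ is the special fiber of a proper flat family over a
smooth curve, with general fiber $\PP_1$, and that $c_0$ extends to a
morphism from the total space to $Z$. Nearby fibers are mapped into
the open set $D$, and their images pass arbitrarily close to $p$ and
$q$. Hence there is a map $c:\PP_1\to D$ with
$(c(0),c(\infty))\in\mathcal U$.

Because $\mathcal U$ is an open orbit, the vector fields in
$\mathfrak g$ which vanish at $c(0)$ span the tangent space at
$c(\infty)$. So the sections of $c^*TZ$ which vanish at $0$ generate
the fiber at $\infty$. It follows that every line bundle summand of
$c^*TZ$ has positive degree.
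\end{proof}

\noindent{\it Proof of Theorem \ref{flag}.}
If $D$ is cycle connected, then it is dominable at some point by
Proposition \ref{very free} and Theorem \ref{rational}. Since $G_0$ is
transitive, $D$ is Oka by Corollary \ref{permanence}. Conditions (2)
and (3) are equivalent by Theorem \ref{oka}. If $D$ is not cycle
connected, then $D\cong C_0\times\widehat D$ carries nonconstant
bounded holomorphic functions, and (3) fails by Liouville's theorem.
\qed

\begin{corollary}
If $D$ is cycle connected and $\Gamma$ is a group of automorphisms
acting freely and properly discontinuously, then $\Gamma\backslash D$
is an Oka manifold. Every flag domain of a semisimple real form is the
product of an Oka manifold and a bounded symmetric domain, where
either factor may be a point.
\end{corollary}

\begin{proof}
The first statement follows from Corollary \ref{permanence}. For the
second, write the domain as a product of flag domains of the simple
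factors. Each of these is compact, cycle connected, or of the form
$C_0\times\widehat D$. Flag manifolds are Oka, and so are products of
Oka manifolds.
\end{proof}

\noindent{\bf Example.} If $G_0$ is not of Hermitian type, all of its
flag domains are cycle connected. Thus
$\PP_n(\C)\setminus\PP_n(\R)$, the open orbit of
$\mathrm{SL}_{n+1}(\R)$, is Oka for all $n\geq2$. So is the period
domain of marked K3 surfaces, where $G_0=\mathrm{SO}_0(3,19)$. The
same holds for the period domains of weight two with $h^{2,0}\geq2$
and $h^{1,1}\geq3$, although in these every entire curve satisfying
Griffiths transversality is constant (\cite{GS}).

\subsection*{Further examples}
We conclude with the remaining statements of the Introduction.

\medskip\noindent{\it Proof of Corollary \ref{examples}.}
Every point of a rationally connected projective manifold lies on a
very free rational curve, and Fano manifolds are rationally connected
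(\cite[IV.3.9 and V.2.13]{Kol}). A twistor space is fibered by smooth
rational curves with normal bundle
$\mathcal O(1)\oplus\mathcal O(1)$ (\cite{AHS}), and these are very
free. In both cases Theorems \ref{rational} and \ref{oka} apply.
Kummer surfaces are strongly dominable by \cite{FL}, so they are Oka
by Theorem \ref{oka}.

Finally, a finitely presented group is the fundamental group of a
closed oriented smooth four-manifold. By Taubes' theorem \cite{T}, the
connected sum of this manifold with sufficiently many copies of
$\overline{\PP_2(\C)}$ has an anti-self-dual metric. Its twistor space
is a two-sphere bundle over it, and is therefore a compact Oka
threefold with the given fundamental group. \qed

\end{document}
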